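\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\disc}{\operatorname{disc}}

\begin{document}

\title{The entropy of the Shanks--R\'enyi prime number race}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the generalized Riemann hypothesis (GRH) and the linear independence conjecture (LI), we determine the typical size of the densities in the race among all reduced residue classes modulo $q$. Almost every ordering is rarer than $1/\varphi(q)!$ by a factor $\exp((c_q+o(1))\varphi(q)/\log^2q)$, while the ordering observed at almost every $x$ is more frequent by a factor of the same form. The constant $c_q$ is explicit and tends to $0.77\ldots$ along the primes. More generally, we find the asymptotic deficit in the Shannon entropy of the race among a typical set of $n$ classes, whenever $n/(\varphi(q)^{1/2}\log q)\to\infty$.
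\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The comparison of primes in different residue classes goes back to a letter of Chebyshev from 1853 about the modulus $4$. A century later, Knapowski and Tur\'an \cite{KT} recorded the general problem, now named after Shanks and R\'enyi. Given a tuple $\ba=(a_1,\dots,a_n)$ of distinct reduced classes modulo $q$, one asks whether, and how often,
\[
\pi(x;q,a_1)>\pi(x;q,a_2)>\cdots>\pi(x;q,a_n).
\]

In 1994, Rubinstein and Sarnak \cite{RS} proved that these $x$ have a positive logarithmic density $\delta(\ba)$. They assumed GRH together with LI, which asserts that the nonnegative ordinates of the nontrivial zeros of the Dirichlet $L$-functions modulo $q$ are linearly independent over $\mathbb Q$. They also showed that $\delta(\ba)\to1/n!$ as $q\to\infty$ with $n$ fixed. Feuerverger and Martin \cite{FeM} then asked how the densities behave when $n$ grows with $q$.

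Lamzouri \cite{La1} proved that $\delta(\ba)\sim1/n!$ for $n=o(\sqrt{\log q})$, and Harper and Lamzouri \cite{HL} extended this to $n=o(\log q/(\log\log q)^4)$. For all large $n\le\varphi(q)$, Ford, Harper and Lamzouri \cite{FHL} constructed special tuples for which $\delta(\ba)$ differs from $1/n!$, in either direction, by a factor of at least
\begin{equation}\label{fhl}
\exp\left(\frac{\min\{n,\varphi(q)^{1/50}\}}{C\log q}\right).
\end{equation}
These results leave two basic questions about the full race $n=\varphi(q)$ unanswered. How large is the density of a typical ordering? How many orderings does one need to account for most $x$?

In this paper, we answer both questions for all large moduli. For prime moduli the answer is as follows.

\begin{corollary}\label{cor:full}
Assume GRH and LI. Let $q\to\infty$ through the primes, and put
\[
c=\frac14\bigg(1+\log^22+2\sum_p\frac{\log^2p}{p^2-1}\bigg)=0.77\ldots.
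\]
Then all but $o(\varphi(q)!)$ orderings $\ba$ of the reduced classes satisfy
\[
\delta(\ba)=\frac1{\varphi(q)!}\exp\left(-(c+o(1))\frac{q}{\log^2q}\right).
\]
Moreover, for fixed $0<\beta<1$, the least number of orderings whose densities add up to at least $\beta$ is
\[
\varphi(q)!\,\exp\left(-(c+o(1))\frac{q}{\log^2q}\right).
\]
\end{corollary}

In particular, a bias far stronger than \eqref{fhl} is the rule. Almost every ordering is exponentially rarer than average, and the primes spend almost all of their time in an exponentially small proportion of the orderings. We prove the counterpart of the second assertion for almost all races with $n$ contestants, down to $n$ of about $\varphi(q)^{1/2}\log q$ (see Theorem \ref{thm:entropy} and Corollary \ref{cor:cover}).

\section*{Notation and convention}

We assume GRH and LI throughout, and all limits are taken as $q\to\infty$, with $n=n(q)$.
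\begin{itemize}
\item $G=(\mathbb Z/q\mathbb Z)^\times$, $N=\varphi(q)$ and $\alpha=n/N$.
\item $S$ is an $n$-element subset of $G$, and ``almost all'' means all but a proportion $o(1)$.
\item A subscript $S$ denotes the restriction of a vector or matrix to the coordinates in $S$, or the corresponding marginal of a measure.
\item $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_{\HS}$ are the Euclidean, operator and Hilbert--Schmidt norms.
\item $\lambda$ is the standard Gaussian measure, $g$ is its density (in any dimension), and $\Phi$ is the normal distribution function.
\item $\KL(\cdot\,\|\,\cdot)$ is relative entropy.
\item $\chi^*$ is the primitive character inducing $\chi$, and $q_\chi$ is its conductor.
\end{itemize}
We use the basic properties of entropy, mutual information and Fisher information as in \cite{CT}. We also use two facts about a probability measure $\nu=e^{-U}dx$ with $\nabla^2U\ge\kappa I$, where $\kappa>0$. A $1$-Lipschitz function exceeds its mean by $t$ with probability at most $e^{-\kappa t^2/2}$ \cite{BGL}. Any $\mu$ can be coupled with $\nu$ at mean square distance at most $2\KL(\mu\|\nu)/\kappa$ (Talagrand's inequality, see \cite{OV}).

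\section{Preliminaries}

For $\chi\ne\chi_0$, let
\[
b(\chi)=\sum_\gamma\frac1{\frac14+\gamma^2},\qquad b_2(\chi)=\sum_\gamma\frac1{(\frac14+\gamma^2)^2},
\]
where $\gamma$ runs over the ordinates, of both signs, of the nontrivial zeros of $L(s,\chi^*)$. Both sums are unchanged when $\chi$ is replaced by $\bar\chi$. We define
\[
\ell=\frac1{N-1}\sum_{\chi\ne\chi_0}b(\chi),\qquad V_q=\frac1N\sum_{\chi\ne\chi_0}(b(\chi)-\ell)^2,
\]
and
\begin{equation}\label{defD}
D=D(q,n)=\frac1{4\ell^2}\left(V_q\frac{n^2}{N}+\frac{n^4}{N^3}\right).
\end{equation}

\begin{proposition}\label{prop:arith}
We have $\ell=\log q+O(\log\log q)$ and $1\ll V_q\ll\log^2\ell$. Every $\chi\neq\chi_0$ satisfies
\[
b(\chi)=\log q_\chi+O(\log\ell),\qquad b_2(\chi)=2b(\chi)+O(\log^2\ell),
\]
and all but $O(N\ell^{-50})$ of them satisfy $|b(\chi)-\ell|\le\ell^{1/100}$. If $q$ is prime, then
\[
V_q=\log^22+2\sum_p\frac{\log^2p}{p^2-1}+o(1).
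\]
\end{proposition}

Attach to the positive ordinates independent angles $\theta_\gamma$, uniform on $[0,2\pi]$, and let $Z_0$ be an independent standard Gaussian. For $a\in G$, put
\[
X_a=\frac{Z_0}{\sqrt N}+\frac1{\sqrt{N\ell}}\bigg(-\sum_{\substack{\chi\ne\chi_0\\ \chi\text{ real}}}\chi(a)+\sum_{\chi\ne\chi_0}\sum_{\gamma_\chi>0}\frac{2\operatorname{Re}(\chi(a)e^{i\theta_{\gamma_\chi}})}{(\frac14+\gamma_\chi^2)^{1/2}}\bigg).
\]
The term $Z_0$ does not affect the order of the coordinates. So the theorem of Rubinstein and Sarnak \cite{RS}, in the form recalled in \cite[Section 2]{FHL}, reads
\[
\delta(\ba)=\PP(X_{a_1}>\cdots>X_{a_n}).
\]
We write $\mu$ for the law of $X$ and $m$ for its mean. There are $q^{o(1)}$ real characters, so $|m_a|\le N^{-1/2+o(1)}$.

We split $\R^G$ into orthogonal \emph{blocks}, indexed by $j$. A pair of complex characters $\{\chi,\bar\chi\}$ gives the plane with orthonormal basis $\sqrt{2/N}\operatorname{Re}\chi$, $\sqrt{2/N}\operatorname{Im}\chi$. A real character gives the line spanned by $\chi/\sqrt N$. The components $z_j$ of $X$ in the blocks are independent. After relabelling the angles and changing their signs, a complex block has the form
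\begin{equation}\label{block}
z_j=\sum_\gamma r_\gamma(\cos\theta_\gamma,\sin\theta_\gamma),\qquad r_\gamma^2=\frac2{\ell(\frac14+\gamma^2)},
\end{equation}
where $\gamma$ runs over all ordinates of $\chi$. A nonprincipal real block has the form $-\ell^{-1/2}+\sqrt2\sum_{\gamma>0}r_\gamma\cos\theta_\gamma$, and the principal block is $Z_0$.

Hence $X$ has covariance matrix $I+A$, where $A$ acts on the block of $\chi\neq\chi_0$ as the scalar $\epsilon_j=b(\chi)/\ell-1$, and as $0$ on the principal block. The entry $A_{ab}$ depends only on $a/b$, and
\begin{equation}\label{cov}
A_{aa}=0,\qquad\sum_bA_{ab}^2=\frac{V_q}{\ell^2},\qquad-1<\epsilon_j\le o(1).
\end{equation}
A block is \emph{good} if it is complex and $|b(\chi)-\ell|\le\ell^{1/100}$. The other $O(N\ell^{-50})$ blocks are \emph{bad}.

We call a race \emph{sparse} if $\alpha<(\log q)^{-1/3}$, and \emph{dense} otherwise. Sparse races are Gaussian to the accuracy that we need.

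\begin{proposition}\label{prop:gauss}
Suppose that $D\to\infty$ and $\alpha<(\log q)^{-1/3}$. Then for almost all $S$,
\[
\KL\big(\mu_S\,\|\,\mathcal N(m_S,I+A_S)\big)=o(D).
\]
\end{proposition}

\section{Main results}

Our first theorem describes the ordering observed at a typical $x$. Its hypothesis $D\to\infty$ holds whenever $n/(\sqrt N\log q)\to\infty$.

\begin{theorem}\label{thm:entropy}
Assume GRH and LI. Let $n\le\varphi(q)$ satisfy $D\to\infty$. Then for almost all $S$,
\[
\sum_{\ba}\delta(\ba)\,\big|\log(n!\,\delta(\ba))-D\big|=o(D),
\]
where $\ba$ runs over the orderings of $S$. In particular, the entropy of the race is
\[
-\sum_{\ba}\delta(\ba)\log\delta(\ba)=\log n!-(1+o(1))D.
\]
\end{theorem}

The second theorem describes an ordering chosen uniformly at random.

\begin{theorem}\label{thm:typical}
Assume GRH and LI. Let $\varphi(q)/(\log q)^{1/3}\le n\le\varphi(q)$. Then almost all $n$-tuples $\ba$ of distinct reduced classes satisfy
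\[
\delta(\ba)=\frac1{n!}\exp\big(-(1+o(1))D\big).
\]
\end{theorem}

When $n=\varphi(q)$ the only set is $S=G$, and $D\sim c_q\varphi(q)/\log^2q$ with $c_q=(V_q+1)/4$.

\begin{corollary}\label{cor:cover}
Under the hypotheses of Theorem \ref{thm:entropy}, fix $0<\beta<1$. For almost all $S$, the least number of orderings of $S$ whose densities add up to at least $\beta$ is $n!\exp(-(1+o(1))D)$.
\end{corollary}

\begin{remark}
The first term of \eqref{defD} collects the weak correlations between pairs of contestants. The second comes from fourth cumulants, and is comparable with the first when $n\asymp\varphi(q)$ and $q$ is prime. A Gaussian approximation alone therefore does not give the constant in Corollary \ref{cor:full}.
\end{remark}

The proofs draw on several known techniques. Fourier inversion of a product of Bessel functions was used to compare races with Gaussian vectors by Lamzouri \cite{La1} and, for short intervals, by Leung \cite{Le}. We apply it to one block at a time, and pass from an Edgeworth expansion to entropy in the spirit of \cite{BCG}. The proof of Proposition \ref{prop:gauss} combines de Bruijn's identity with a Stein kernel, following \cite{NPS,LNP}. An entropic central limit theorem for projections, such as that of Bubeck and Ganguly \cite{BG}, saves a factor $\alpha^2$, which corresponds to $O(D)$ here. We obtain the necessary further saving from a mutual information bound. Replacing ranks by an independent Gaussian sample is a device of Bell and Doksum \cite{BD}.

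\section{Useful lemmas}

Put $\eta=\ell^{-0.98}$. Fix a constant $B\ge100$, on which implied constants may depend, and let
\[
\cB=\{z:|z|^2\le2B\log\ell\}.
\]
The number of ordinates of $\chi$ with $|\gamma|\le H$ is
\begin{equation}\label{count}
\frac H\pi\log\frac{q_\chi H}{2\pi e}+O(\log q_\chi H)\qquad(H\ge4),
\end{equation}
by \cite[Chapter 14]{MV}. So there is an absolute $H_0$ such that at least $24\log q_\chi$ ordinates satisfy $H_0<|\gamma|\le2H_0$. We call these ordinates \emph{central}. They have $r_\gamma\asymp\ell^{-1/2}$. We also use the bound
\begin{equation}\label{bessel}
|J_0(x)|\le(1+x^2)^{-1/4},
\end{equation}
which follows from $|J_0(x)|\le e^{-x^2/4}$ for $|x|\le1$ and $|J_0(x)|^2\le2/(\pi|x|)$.

\begin{lemma}\label{lem:any}
Every $z_j$ has a density $f_j$, and the following hold uniformly in $j$.
\begin{enumerate}
\item[(i)] The Fisher information $\int|\nabla f_j|^2/f_j$ is $O(\ell)$.
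\item[(ii)] We have $f_j(z)\ll\ell\exp(-(\frac12-o(1))|z|^2)$. Hence, for $1\le k\le B/2$,
\[
\int(f_j/g)^kg\ll\ell^k,\qquad\int_{z\notin\cB}(f_j/g)^kg\ll\ell^{-49}.
\]
\item[(iii)] For $|z|\le3\sqrt\ell$ we have $f_j(z)\ge\exp(-q^{o(1)})$. If $q_\chi\ge\sqrt q$, then $f_j(z)\ge\exp(-\ell^4)$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
The principal block is trivial. Otherwise, write $z_j=W+W'$, where $W$ is the sum of twelve central terms. The variable $\sqrt\ell\,W$ is bounded, and its characteristic function is $O((1+|\xi|)^{-6})$ by \eqref{bessel}. So its density $h$ is bounded and has bounded second derivatives. As $h\ge0$, Taylor's theorem gives $|\nabla h|^2\ll h$. Thus $W$ has density $O(\ell)$ and Fisher information $O(\ell)$. Adding an independent variable decreases Fisher information, which proves (i).

Next, $f_j(z)\ll\ell\,\PP(|W'-z|\le C\ell^{-1/2})$. Since $\E e^{s\cos\theta}\le e^{s^2/4}$, the projection of $W'-\E W'$ on any unit vector is subgaussian with variance parameter $b(\chi)/\ell\le1+o(1)$. Projecting on $z/|z|$ proves (ii).

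For (iii), take $H=\ell^2$ if $q_\chi\ge\sqrt q$, and $H=\exp(\ell^{2/3})$ otherwise. By \eqref{count}, there are $O(H\ell)$ ordinates with $|\gamma|\le H$, and
\[
\sqrt\ell\log\ell\ll\sum_{|\gamma|\le H}r_\gamma\ll\ell^2,\qquad\sum_{|\gamma|>H}r_\gamma^2\ll\ell^{-2}.
\]
Set aside two central terms, or one if the block is real. Their sum has density $\gg1$ on some ball of radius $r\asymp\ell^{-1/2}$. Indeed, the sum of uniform points on circles of radii $r_1\ge r_2$ has density at least $1/(2\pi^2r_1r_2)$ on the annulus $r_1-r_2<|z|<r_1+r_2$.

Each of the other terms with $|\gamma|\le H$ has length $O(\ell^{-1/2})$. So their angles can be chosen to make their sum any prescribed point of norm at most $4\sqrt\ell$. The sum moves by less than $r/2$ when each angle moves by at most $\ell^{-3}$. By Chebyshev's inequality, the terms with $|\gamma|>H$ have a sum of norm less than $r/2$ with probability at least $1/2$. Hence $f_j(z)\ge\exp(-O(H\ell\log\ell))$.
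\end{proof}

Write $X=m+Z_0e_0+\sum_\gamma Y_\gamma(\theta_\gamma)$, where $e_0=\chi_0/\sqrt N$, and let a prime denote differentiation in the angle. We define
\[
\tau=e_0e_0^{\mathsf T}+\sum_\gamma Y_\gamma'Y_\gamma'^{\mathsf T},\qquad\Omega=\tau-(I+A).
\]
This is the usual Stein kernel of a Laplace eigenfunction, here on a torus (compare \cite{Me,LNP}). The matrix $\Omega$ has mean zero and is block diagonal, with blocks $\Omega_j$.

\begin{lemma}\label{lem:stein}
We have $0\le\tau\le3I$, and $\Omega_{ab}$ depends only on the product $ab$. For Lipschitz $f$,
\[
\E[(X-m)f(X)]=\E[\tau\nabla f(X)],\qquad\Var f(X)\le3\,\E|\nabla f(X)|^2.
\]
\end{lemma}

\begin{proof}
Each nonprincipal block of $\tau$ has trace at most $2b(\chi)/\ell\le3$. For a complex block, \eqref{block} gives
\begin{equation}\label{omega}
\Omega_j=-\frac12\sum_\gamma r_\gamma^2\begin{pmatrix}\cos2\theta_\gamma&\sin2\theta_\gamma\\ \sin2\theta_\gamma&-\cos2\theta_\gamma\end{pmatrix}.
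\end{equation}
As a matrix indexed by $G$, this is a linear combination of $\operatorname{Re}\chi(ab)$ and $\operatorname{Im}\chi(ab)$. A real block gives a multiple of $\chi(ab)$. The identity follows from $Y_\gamma''=-Y_\gamma$ by integrating by parts in each variable. Finally, the Poincar\'e inequalities for the circle and the Gaussian tensorize to give $\Var f(X)\le\E\langle\tau\nabla f,\nabla f\rangle$.
\end{proof}

For a good block, put $u=|z|^2/2$ and
\[
P_j(z)=\epsilon_j(u-1)-\kappa_j(u^2-4u+2),\qquad\kappa_j=\frac{b_2(\chi)}{4\ell^2}=\frac{1+o(1)}{2\ell}.
\]
The polynomials $u-1$ and $u^2-4u+2$ are combinations of Hermite polynomials of degree exactly $2$ and $4$. Their squared norms in $L^2(\lambda)$ are $1$ and $4$.

\begin{lemma}\label{lem:good}
Uniformly for good $j$ and $z\in\cB$,
\[
f_j(z)=g(z)\big(1+P_j(z)+O(\eta^2)\big),\qquad\big\|\E[\Omega_j\mid z_j=z]\big\|\ll\eta.
\]
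\end{lemma}

\begin{proof}
We have $\hat f_j(\xi)=\prod_\gamma J_0(r_\gamma|\xi|)$. There are $\gg\ell$ central ordinates. So by \eqref{bessel} the product is at most $(1+c_0|\xi|^2/\ell)^{-c_0\ell}$ in modulus for some $c_0>0$, even with one factor removed. The integral of this bound over $|\xi|>\log\ell$ is smaller than any power of $1/\ell$.

For $|\xi|\le\log\ell$, use $\log J_0(x)=-x^2/4-x^4/64-\cdots$ and $\sum r_\gamma^{2k}\ll_k\ell^{1-k}$. Since $|\epsilon_j|\le\ell^{-0.99}$, Taylor expansion to a sufficiently high fixed order gives
\[
\hat f_j(\xi)=e^{-|\xi|^2/2}\Big(1-\frac{\epsilon_j}2|\xi|^2-\frac{\kappa_j}4|\xi|^4+\mathcal R(\xi)\Big)+O(\ell^{-B-3}),
\]
where $\mathcal R$ is a polynomial of bounded degree with coefficients $O(\ell^{-1.98})$. As $g\gg\ell^{-B}$ on $\cB$, Fourier inversion proves the first claim.

By \eqref{omega}, each entry of $\E[\Omega_je^{i\langle\xi,z_j\rangle}]$ equals $\pm\frac12\cos(2\arg\xi)$ or $\pm\frac12\sin(2\arg\xi)$ times
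\[
\sum_\gamma r_\gamma^2J_2(r_\gamma|\xi|)\prod_{\gamma'\ne\gamma}J_0(r_{\gamma'}|\xi|).
\]
The range $|\xi|>\log\ell$ is negligible as before. Near $0$, the function $J_2(x)/J_0(x)$ is $x^2$ times a power series in $x^2$. So for $|\xi|\le\log\ell$ each entry is $e^{-|\xi|^2/2}$ times a polynomial of bounded degree with coefficients $O(1/\ell)$, plus $O(\ell^{-B-3})$. Inversion gives $f_j(z)\|\E[\Omega_j\mid z_j=z]\|\ll\eta g(z)$ on $\cB$, and $f_j\asymp g$ there.
\end{proof}

Choose $S$ uniformly at random. For disjoint sets $I$ and $I'$, the events $I\subseteq S$ and $I'\subseteq S$ have nonpositive covariance. We use this in the next lemma and in Lemma \ref{lem:variance}.

\begin{lemma}\label{lem:sets}
Suppose that $D\to\infty$. Then almost all $S$ have the following properties.
\begin{enumerate}
\item[(i)] $\|A_S\|_{\HS}^2=(1+o(1))\alpha^2NV_q/\ell^2$.
\item[(ii)] $\|M_S\|_{\HS}\ll\alpha\|M\|_{\HS}$ for every matrix $M$ such that $M_{ab}$ depends only on $ab$.
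\item[(iii)] If the race is sparse, then $\|A_S\|=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $V_q\ll\log^2\ell$, the hypothesis gives $\alpha^2N\ge\ell$ for large $q$. Put $v=V_q/\ell^2$. By \eqref{cov}, the mean of $\|A_S\|_{\HS}^2$ is asymptotic to $\alpha^2Nv$. Discarding disjoint pairs shows that its variance is $O(\alpha^2Nv^2)$. This proves (i).

For the rest, include each class in $S$ independently with probability $\alpha$. Then $|S|=n$ with probability at least $1/(N+1)$, so it suffices that each claim fail with probability $o(1/N)$.

Fix $h\in G$. The number of solutions of $ab=h$ in $S$ is $2W_1+W_2$, where $W_1$ and $W_2$ are binomial with means at most $\alpha^2N$. By Chernoff's bound it is $O(\alpha^2N)$ outside an event of probability $O(e^{-10\ell})$. A union bound over $h$ gives (ii), as $ab=h$ has exactly $N$ solutions in $G$.

Let $\Pi$ be the orthogonal projection on the bad blocks. Then $\|A_S\|\le\ell^{-0.99}+\|\Pi_S\|$. The columns $v_a$ of $\Pi$ have the same squared norm $\varrho\ll\ell^{-50}$, and $\|\Pi_S\|=\|\sum_{a\in S}v_av_a^{\mathsf T}\|$. The last sum has mean $\alpha\Pi$. The matrix Chernoff bound \cite[Theorem 1.1]{Tr} gives $\PP(\|\Pi_S\|\ge s)\le N(e\alpha/s)^{s/\varrho}$ for $s\ge\alpha$. Taking $s=10\ell^{-1/3}$ proves (iii).
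\end{proof}

For a Lipschitz function $U$, let $\lambda^U$ be the probability measure proportional to $e^U\lambda$. For a smooth Lipschitz function $W$, let
\[
\mathcal VW(x)=\int_0^1\int\nabla W\big(tx+\sqrt{1-t^2}\,y\big)\,d\lambda(y)\,dt.
\]

\begin{lemma}\label{lem:tilt}
For smooth Lipschitz $U$ and $W$, we have $\Var_\lambda W=\E_\lambda\langle\nabla W,\mathcal VW\rangle$ and
\[
\E_{\lambda^U}W-\E_\lambda W=\E_{\lambda^U}\langle\nabla U,\mathcal VW\rangle.
\]
In particular, $|\E_{\lambda^U}W-\E_\lambda W|\le\Lip(U)\Lip(W)$.
\end{lemma}

\begin{proof}
Take $f=W$ and $f=e^U$ in the Gaussian covariance identity $\operatorname{Cov}_\lambda(f,W)=\E_\lambda\langle\nabla f,\mathcal VW\rangle$ (see \cite[Section 2.9]{NP}).
\end{proof}

For $x\in\R^n$, let $x^\downarrow$ be its decreasing rearrangement and $F_x$ its empirical distribution function. Put $\disc(x)=\int(F_x-\Phi)^2\,d\Phi$. Let $\psi_K$ truncate each coordinate to $[-K,K]$.

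\begin{lemma}\label{lem:sort}
For $x,y\in\R^n$, we have $|x^\downarrow-y^\downarrow|\le|x-y|$ and
\[
|\psi_K(x)^\downarrow-\psi_K(y)^\downarrow|^2\ll ne^{K^2}\big(\disc(x)+\disc(y)\big).
\]
If $Z\sim\mathcal N(0,C)$, where $C\le2I$ has unit diagonal, then $\E\disc(Z)\ll1/n$.
\end{lemma}

\begin{proof}
The first claim is the rearrangement inequality. Let $H=F_x\circ\Phi^{-1}$, with quantile function $H^{-1}$. Integrate $2|s-t|$ over the region between the graph of $H$ and the diagonal, in both orders. This gives
\[
\int_0^1(H^{-1}(t)-t)^2\,dt=\int_0^1(H(s)-s)^2\,ds=\disc(x).
\]
The second claim follows, as $\psi_K\circ\Phi^{-1}$ has Lipschitz constant $\sqrt{2\pi}\,e^{K^2/2}$.

Let $h_k$ be the normalized Hermite coefficients of $1_{(-\infty,s]}$. Then
\[
\Var F_Z(s)=n^{-2}\sum_{k\ge1}h_k^2\sum_{a,b}C_{ab}^k.
\]
The inner sum is at most $2n$ for $k=1$, and at most $\|C\|_{\HS}^2\le4n$ for $k\ge2$.
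\end{proof}

\section{Proof of Proposition \ref{prop:arith}}

By \cite[Corollary 10.18]{MV} (see also \cite[Section 3]{FiM}),
\begin{equation}\label{vorhauer}
b(\chi)=\log\frac{q_\chi}\pi-\gamma_0-(1+\chi(-1))\log2+2\operatorname{Re}\frac{L'}L(1,\chi^*),
\end{equation}
where $\gamma_0$ is Euler's constant. GRH gives $\sum_{k\le t}\Lambda(k)\chi^*(k)\ll\sqrt t\log^2qt$. With $y=\log^5q$, partial summation yields
\begin{equation}\label{short}
\frac{L'}L(1,\chi^*)=-\sum_{k\le y}\frac{\Lambda(k)\chi^*(k)}k+o(1)\ll\log\log q,
\end{equation}
and likewise $(L'/L)'(1,\chi^*)\ll(\log\log q)^2$. Hence $b(\chi)=\log q_\chi+O(\log\log q)$.

For $\rho=\frac12+i\gamma$, squaring $|\rho|^{-2}=\rho^{-1}+(1-\rho)^{-1}$ gives
\[
|\rho|^{-4}=2|\rho|^{-2}+2\operatorname{Re}(1-\rho)^{-2}.
\]
The Hadamard product shows that $\sum_\rho(1-\rho)^{-2}=-(L'/L)'(1,\chi^*)+O(1)$. Thus $b_2(\chi)=2b(\chi)+O((\log\log q)^2)$.

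For a uniformly random $\chi$, the $p$-adic valuations of $q/q_\chi$ are independent, and each is at least $k$ with probability at most $2p^{-k}$. Taking $s=1/\log\log q$, we obtain
\[
\frac1N\sum_\chi(q/q_\chi)^s\le\prod_{p\mid q}\Big(1+O\Big(\frac{p^s-1}p\Big)\Big)\ll1.
\]
Here the primes $p\le\log q$ contribute $O(s\sum_{p\le\log q}(\log p)/p)=O(1)$ to the logarithm. There are $O(\log q)$ larger prime factors, and each contributes $O(1/\log q)$. This exponential moment gives the estimate for $\ell$, the upper bound for $V_q$ and the count of exceptional characters.

Lamzouri \cite[Proposition 6.1]{La2} (see \cite[Lemma 2.2]{HL}) proved that
\[
\sum_{\chi\ne\chi_0}\chi(-1)b(\chi)=-N\log2+O(\log^2q).
\]
By Cauchy--Schwarz, $V_q\ge\log^22+o(1)$.

If $q$ is prime, then $q_\chi=q$, and the classes $\pm1$ and $k^{\pm1}$ with $2\le k\le y$ are distinct. So \eqref{vorhauer}, \eqref{short} and orthogonality give $V_q=\log^22+2\sum_k\Lambda(k)^2/k^2+o(1)$, as claimed. \qed

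\section{Proof of Proposition \ref{prop:gauss}}

Fix $S$ as in Lemma \ref{lem:sets}, and let $J$ be the relative entropy to be bounded. For $t>0$, put
\[
Y=X_S+\sqrt{t/2}\,Z',\qquad X_t=Y+\sqrt{t/2}\,Z'',
\]
where $Z'$ and $Z''$ are independent standard Gaussian vectors in $\R^S$. The covariance $C_t=(1+t)I+A_S$ of $X_t$ satisfies $\|C_t^{-1}\|\ll1/(1+t)$. Let $s_t$ be minus the gradient of the logarithm of the density of $X_t$, evaluated at $X_t$. De Bruijn's identity gives
\begin{equation}\label{debruijn}
J=\frac12\int_0^\infty\mathcal I(t)\,dt,\qquad\mathcal I(t)=\E|s_t|^2-\operatorname{tr}C_t^{-1}=\E|s_t-C_t^{-1}(X_t-m_S)|^2.
\end{equation}
Fisher information decreases under taking marginals and convolutions. So Lemma \ref{lem:any}(i) gives $\mathcal I(t)\ll N\ell$, which we use for very small $t$.

For other $t$, put $\overline\Omega=\E[\Omega\mid Y]$. Let $f$ be a test function. By Lemma \ref{lem:stein} and Gaussian integration by parts,
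\begin{align*}
\E[(X_t-m_S)f(X_t)]&=\E[(C_t+\Omega_S)\nabla f(X_t)]=\E[(C_t+\overline\Omega_S)\nabla f(X_t)]\\
&=\E\big[\big(C_ts_t+\sqrt{2/t}\;\overline\Omega_SZ''\big)f(X_t)\big].
\end{align*}
Hence $X_t-m_S-C_ts_t=\sqrt{2/t}\,\E[\overline\Omega_SZ''\mid X_t]$. The vector $Z''$ is independent of $\overline\Omega$, and $\overline\Omega_{ab}$ depends only on $ab$. So Lemma \ref{lem:sets}(ii) yields
\begin{equation}\label{fisher}
\mathcal I(t)\ll\frac{\E\|\overline\Omega_S\|_{\HS}^2}{t(1+t)^2}\ll\frac{\alpha^2}{t(1+t)^2}\sum_j\E\big\|\E[\Omega_j\mid Y]\big\|_{\HS}^2.
\end{equation}

We now use that $Y$ carries little information about a typical block. Put $\omega_j=\E[\Omega_j\mid z_j]$. Given $z_j$, the matrix $\Omega_j$ is independent of $Y$, so $\E[\Omega_j\mid Y]=\E[\omega_j\mid Y]$. The matrix $\omega_j$ is bounded and has mean zero. If $j$ is good, then $\omega_j1_{\cB}(z_j)\ll\eta$ by Lemma \ref{lem:good}, and $\PP(z_j\notin\cB)\ll\ell^{-49}$ by Lemma \ref{lem:any}(ii). Pinsker's inequality, applied to the law of $z_j$ given $Y$, therefore gives
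\[
\E\big\|\E[\omega_j\mid Y]\big\|_{\HS}^2\ll\eta^2I(z_j;Y)+\ell^{-49},
\]
where $I(\cdot\,;\cdot)$ is mutual information. As the blocks are independent and each $X_a$ has variance $1$,
\[
\sum_jI(z_j;Y)\le I(X;Y)\le\frac n2\log\Big(1+\frac2t\Big).
\]
Each bad block contributes $O(1)$. So the sum in \eqref{fisher} is $O(\eta^2n\log(1+2/t)+N\ell^{-49})$.

Split \eqref{debruijn} at $t_0=\alpha^2\ell^{-4}$, and put $h=\log(1/t_0)$, so that $h\ll\log(\ell/\alpha)\ll\ell$. We obtain
\[
J\ll t_0N\ell+\alpha^2(\eta^2nh^2+N\ell^{-49}h)\ll\frac{\alpha^2N}{\ell^2}\Big(\frac1\ell+\alpha\ell^{0.04}\log^2\frac\ell\alpha\Big).
\]
The last factor tends to $0$ since $\alpha\ll\ell^{-1/3}$. As $D\gg\alpha^2N/\ell^2$, the proposition follows. \qed

\section{Proof of Theorem \ref{thm:entropy}}

Let $\ba$ be the random ordering of $X_S$, and put $\Xi=\log(n!\,\delta(\ba))$. We must show that $\E|\Xi-D|=o(D)$. Let $X'$ be obtained from an independent standard Gaussian vector in $\R^S$ by rearranging its coordinates into the order $\ba$.

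\begin{lemma}\label{lem:reduce}
It suffices to prove the following for almost all $S$.
\begin{enumerate}
\item[(A)] $\KL(\mu_S\|\lambda_S)\le(1+o(1))D$.
\item[(B)] For each fixed $\varepsilon>0$, there is a function $\Theta$ on $\R^S$ such that $\E_{\lambda_S}e^\Theta\le1$ and $\PP(\Theta(X')\ge(1-\varepsilon)D)\to1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under $\lambda_S$ the ordering is uniform. So (A) and the data processing inequality give $\E\,\Xi\le(1+o(1))D$. The law of $X'$ has density $n!\,\delta(\ba)$ with respect to $\lambda_S$ on the cone of vectors with ordering $\ba$. Hence $\E e^{\Theta(X')-\Xi}\le1$ and $\E e^{-\Xi}\le1$. By (B) and Markov's inequality, $\Xi\ge(1-2\varepsilon)D$ with probability $1-o(1)$. Also $\E\max\{-\Xi,0\}\le1$. Thus $\E\max\{D-\Xi,0\}=o(D)$, and the upper bound for $\E\,\Xi$ completes the proof.
\end{proof}

\subsection*{Sparse races}
Take $S$ as in Lemma \ref{lem:sets} and Proposition \ref{prop:gauss}. Since $\alpha\to0$ and $V_q\gg1$, we have $\|A_S\|_{\HS}^2=(4+o(1))D$. Since $\operatorname{tr}A_S=0$ and $\|A_S\|=o(1)$,
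\begin{equation}\label{det}
-\tfrac12\log\det(I\pm A_S)=(1+o(1))D.
\end{equation}
Also $|m_S|^2\le nN^{-1+o(1)}=o(D)$, as $n\ge\sqrt N$. The measures in Proposition \ref{prop:gauss} have the same first and second moments, so
\[
\KL(\mu_S\|\lambda_S)=J+\tfrac12|m_S|^2-\tfrac12\log\det(I+A_S)=(1+o(1))D.
\]
This is (A).

For (B), fix a large $K$ and write $\psi=\psi_K$. We put
\[
Q_S(x)=\tfrac12\langle A_Sx,x\rangle,\qquad\Theta(x)=Q_S(\psi(x))+\tfrac12\log\det(I-A_S).
\]
The form $Q_S$ is affine in each variable. For real $s$ and a standard Gaussian $\xi$, we have $\E e^{s\psi(\xi)}=\E\cosh(s\psi(\xi))\le\E e^{s\xi}$. Removing the truncation one variable at a time gives
\[
\E_{\lambda_S}e^{Q_S\circ\psi}\le\E_{\lambda_S}e^{Q_S}=\det(I-A_S)^{-1/2},
\]
so $\E_{\lambda_S}e^\Theta\le1$.

By Proposition \ref{prop:gauss} and Talagrand's inequality, we may couple $X_S$ with $Z\sim\mathcal N(0,I+A_S)$ so that $\E|X_S-Z|^2=o(D)$. As $X'$ and $X_S$ have the same ordering,
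\[
|\psi(X')-\psi(Z)|\le|\psi(X')^\downarrow-\psi(Z)^\downarrow|+2|X_S-Z|.
\]
So Lemma \ref{lem:sort} gives $\E|\psi(X')-\psi(Z)|^2=O_K(1)+o(D)=o(D)$.

By the Gaussian Poincar\'e inequality, the centred vector $\psi(Z)$ has covariance at most $2I$. Hence $\E|A_S\psi(Z)|^2\ll D$. Cauchy--Schwarz and a second application of the Poincar\'e inequality now give
\[
\E\big|Q_S(\psi(X'))-Q_S(\psi(Z))\big|=o(D),\qquad\Var Q_S(\psi(Z))\ll D.
\]
Let $h_k$ be the normalized Hermite coefficients of the odd function $\psi$. Then
\[
\E Q_S(\psi(Z))=\frac12\sum_{k\text{ odd}}h_k^2\sum_{a,b\in S}A_{ab}^{k+1}\ge(2h_1^2+o(1))D.
\]
Together with \eqref{det}, this shows that $\Theta(X')\ge(2h_1^2-1-o(1))D$ with probability $1-o(1)$. Since $h_1\to1$ as $K\to\infty$, we obtain (B).

\subsection*{Dense races}
Now $D\gg N\ell^{-8/3}$, so that
\begin{equation}\label{slack}
\eta^3N=o(D).
\end{equation}
We replace $\mu$ by a smooth perturbation of $\lambda$. Let $w$ be a smooth radial cutoff with bounded first and second derivatives, equal to $1$ on $\cB$ and to $0$ outside $2\cB$. For $x\in\R^G$ with block components $z_j$, put
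\[
T_j=wP_j,\qquad T(x)=\sum_{j\text{ good}}T_j(z_j),\qquad\nu=\lambda^T.
\]
Each $T_j$ and its first two derivatives are $O(\eta)$. Therefore
\begin{equation}\label{derivs}
|\nabla T|\ll\eta\sqrt N,\qquad\|\nabla^2T\|\ll\eta.
\end{equation}
The function $T_S=\E_\lambda[T\mid x_S]$ obeys the same bounds.

\begin{lemma}\label{lem:renyi}
Let $k=B/2$. Then $\log\E_\nu(d\mu/d\nu)^k\ll\eta^4N$. In particular, $\KL(\mu\|\nu)\ll\eta^4N$.
\end{lemma}

\begin{proof}
Both measures are products over the blocks, with factors $\mu_j$ and $\nu_j$, and $\nu_j$ has density $\asymp g$. For good $j$ we have $\E_\lambda T_j\ll\ell^{-50}$, so $\E_\lambda e^{T_j}=1+O(\eta^2)$. By Lemmas \ref{lem:any}(ii) and \ref{lem:good},
\begin{equation}\label{ratio}
\frac{d\mu_j}{d\nu_j}=1+O(\eta^2)\ \text{ on }\cB,\qquad\int_{\cB}\Big(\frac{d\mu_j}{d\nu_j}-1\Big)d\nu_j\ll\ell^{-49}.
\end{equation}
Expanding the $k$th power on $\cB$ and using Lemma \ref{lem:any}(ii) outside it, we see that a good block contributes a factor $1+O(\eta^4)$. Each of the $O(N\ell^{-50})$ bad blocks contributes a factor $O(\ell^k)$. The last claim is Jensen's inequality.
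\end{proof}

\begin{lemma}\label{lem:variance}
For almost all $S$, we have $\Var_\lambda T_S=(2+o(1))D$.
\end{lemma}

\begin{proof}
Put $Q(x)=\frac12\langle Ax,x\rangle$ and $P=-\sum_{j\text{ good}}\kappa_j(u_j^2-4u_j+2)$, where $u_j=|z_j|^2/2$. By independence of the blocks, $\Var_\lambda(T-Q-P)\ll N\ell^{-50}$. Conditioning on $x_S$ preserves the Hermite degree, so the contributions of $Q$ and $P$ are orthogonal. By \eqref{cov} and Lemma \ref{lem:sets}(i), that of $Q$ is
\[
\tfrac12\|A_S\|_{\HS}^2=(1+o(1))\frac{\alpha^2NV_q}{2\ell^2}.
\]

Expand $P$ in the orthonormal basis of products of Hermite polynomials in the $x_a$. Let $w_I$ be the sum of the squared coefficients of the products involving exactly the variables in $I\subseteq G$. The contribution of $P$ is $\sum_{I\subseteq S}w_I$, and
\[
\sum_Iw_I=4\sum_{j\text{ good}}\kappa_j^2=(1+o(1))\frac N{2\ell^2}.
\]
Up to bounded factors, the Hermite coefficients of $P$ are the coefficients of its homogeneous part of degree $4$. Since $u_j=N^{-1}|\sum_a\chi(a)x_a|^2$, this part is
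\[
-\frac1N\sum_{a,b,c,d}\hat\kappa\Big(\frac{ab}{cd}\Big)x_ax_bx_cx_d,\qquad\hat\kappa(h)=\frac1N\sum_{j\text{ good}}\kappa_j\operatorname{Re}\chi_j(h),
\]
where $\chi_j$ is a character of the block $j$. By Parseval, $\sum_h\hat\kappa(h)^2\ll\ell^{-2}$. For quadruples in which two given indices coincide, we sum first over one of the other indices. This gives $\sum_{|I|<4}w_I\ll\ell^{-2}$. So $\sum_{I\subseteq S}w_I$ has mean $(1+o(1))\alpha^4N/(2\ell^2)$.

The polynomial $P$ is invariant under translation by $G$, whence $\sum_{I\ni a}w_I\ll\ell^{-2}$ for each $a$. Discarding disjoint sets, the variance of $\sum_{I\subseteq S}w_I$ is at most $\sum_a(\sum_{I\ni a}w_I)^2\ll N\ell^{-4}=o(D^2)$. The two contributions add up to $(2+o(1))D$.
\end{proof}

\begin{lemma}\label{lem:F}
Let $F=\log(d\nu_S/d\lambda_S)$. Then $\Lip(F)\ll\eta\sqrt N$ and $\Lip(F-T_S)\ll\eta^2\sqrt N$. For almost all $S$,
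\[
\E_\lambda F=-(1+o(1))D,\qquad\E_\nu F=(1+o(1))D.
\]
\end{lemma}

\begin{proof}
We have $\nabla F=\E_\nu[\nabla_ST\mid x_S]$ and $\nabla T_S=\E_\lambda[\nabla_ST\mid x_S]$. The first bound follows from \eqref{derivs}. For the second, apply Lemma \ref{lem:tilt} in the variables outside $S$, with $U=T$ and $W=\langle v,\nabla_ST\rangle$ for a unit vector $v$.

Put $\Gamma=\langle\nabla T_S,\mathcal VT_S\rangle$. Then $\Lip(\Gamma)\ll\eta^2\sqrt N$, $\E_\lambda\Gamma=\Var_\lambda T_S$ and $\langle\nabla F,\mathcal VF\rangle=\Gamma+O(\eta^3N)$. For $0\le t\le1$, two applications of Lemma \ref{lem:tilt} give
\begin{align*}
\frac d{dt}\log\E_\lambda e^{tF}=\E_{\lambda^{tF}}F&=\E_\lambda F+t\,\E_{\lambda^{tF}}\langle\nabla F,\mathcal VF\rangle\\
&=\E_\lambda F+t\Var_\lambda T_S+O(\eta^3N).
\end{align*}
The integral over $[0,1]$ vanishes, since $\E_\lambda e^F=1$. Hence $\E_\lambda F=-\frac12\Var_\lambda T_S+O(\eta^3N)$. Taking $t=1$ gives $\E_\nu F=\frac12\Var_\lambda T_S+O(\eta^3N)$. Now use \eqref{slack} and Lemma \ref{lem:variance}.
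\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:entropy}]
By \eqref{derivs}, Talagrand's inequality applies to $\nu$. With Lemma \ref{lem:renyi}, it gives $\E_\mu F-\E_\nu F\ll\eta\sqrt N\cdot\eta^2\sqrt N=o(D)$. Since $\KL(\mu_S\|\nu_S)\le\KL(\mu\|\nu)$, we get
\[
\KL(\mu_S\|\lambda_S)=\KL(\mu_S\|\nu_S)+\E_\mu F=(1+o(1))D.
\]
This is (A).

For (B), take $\Theta=F$. Lemma \ref{lem:stein} gives $\Var F(X_S)\ll\eta^2N$, so $F(X_S)=(1+o(1))D$ in probability. It remains to compare $X_S$ with $X'$.

The variable $X_a-m_a$ has variance $1$, and is the sum of a Gaussian and independent centred terms of size $O(N^{-1/2})$. By the Berry--Esseen theorem, $\PP(X_a\le s)=\Phi(s)+O(N^{-1/3})$. Bound $1_{(-\infty,s]}$ above and below by piecewise linear functions of slope $N^{1/4}$, and apply the variance bound of Lemma \ref{lem:stein} to their averages over $S$. This gives $\E\disc(X_S)\ll N^{-1/2}+N^{1/2}/n\ll N^{-1/3}$.

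Now take $K^2=40\log\ell$ in Lemma \ref{lem:sort}. Each $X_a-m_a$ is subgaussian with variance parameter $1$, so truncation changes $X_S$ and $X'$ by $O(N\ell^{-10})$ in mean square. Therefore
\begin{equation}\label{close}
\E|X'-X_S|^2\ll N\ell^{-10}.
\end{equation}
Hence $\E|F(X')-F(X_S)|\ll N\ell^{-5}=o(D)$, which proves (B).
\end{proof}

\section{Proof of Theorem \ref{thm:typical}}

We keep the notation for dense races and take $S$ as in Lemma \ref{lem:F}. Fix $\varepsilon>0$, and choose $B$ so large that $k=B/2$ satisfies $(k-1)\varepsilon\ge4$. Put $\Psi=d\mu_S/d\lambda_S$, so that
\begin{equation}\label{cond}
n!\,\delta(\ba)=\E_{\lambda_S}[\Psi(x)\mid x\text{ has ordering }\ba].
\end{equation}
By Lemma \ref{lem:F} and Gaussian concentration,
\begin{equation}\label{Ftyp}
F=-(1+o(1))D\quad\text{in $\lambda_S$-probability}.
\end{equation}
Typical points for $\lambda_S$ are exponentially rare for $\mu_S$, so the comparisons of the previous section must be strengthened. We do this in two lemmas.

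\begin{lemma}\label{lem:lower}
We have $\Psi\ge\frac12e^{F-\varepsilon D}$ with $\lambda_S$-probability $1-o(1)$.
\end{lemma}

\begin{proof}
Write $R=\log(d\mu/d\nu)=\sum_jR_j(z_j)$, so that $\Psi=e^F\,\E_\nu[e^R\mid x_S]$. The probability measure $\nu'=e^{-F(x_S)}\nu$ has marginal $\lambda_S$, and has the same conditional laws given $x_S$ as $\nu$. So it suffices to show that $\nu'(R\ge-\varepsilon D)\to1$.

The Hessian of $F$ is $\E_\nu[\nabla_S^2T\mid x_S]$ plus a covariance matrix, so it is at least $-O(\eta)I$. Hence $\nu'=e^{-U}dx$ with $\nabla^2U\ge(1-O(\eta))I$. As $\nu'$ is even, concentration gives $\nu'(|z_j|>t)\le4e^{-t^2/5}$. Thus, with $\nu'$-probability $1-o(1)$, every block has $|z_j|\le3\sqrt\ell$, and at most $N\ell^{-10}$ good blocks lie outside $\cB$.

Only $q^{1/2+o(1)}$ characters have $q_\chi<\sqrt q$, and each $\nu_j$ has bounded density. So on this event, by Lemma \ref{lem:any}(iii), the bad blocks and the good blocks outside $\cB$ contribute at least $-O(N\ell^{-6})=-o(D)$ to $R$.

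The remaining part is $R'=\sum_{j\text{ good}}R_j(z_j)1_{\cB}(z_j)$. Under $\nu$ its terms are independent. By \eqref{ratio}, they have size $O(\eta^2)$ and mean $O(\eta^4)$. By Hoeffding's inequality, the event $\mathcal E=\{R'<-\varepsilon D/2\}$ satisfies $\log(1/\nu(\mathcal E))\gg_\varepsilon D^2/(\eta^4N)$. Since $\KL(\nu'\|\nu)=-\E_\lambda F\ll D$, the data processing inequality gives
\[
\nu'(\mathcal E)\le\frac{\KL(\nu'\|\nu)+\log2}{\log(1/\nu(\mathcal E))}\ll_\varepsilon\frac{\eta^4N}D=o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:upper}
Let $y\sim\lambda_S$, and let $x$ be an independent standard Gaussian vector rearranged to have the same ordering as $y$. With probability $1-o(1)$ over $y$,
\[
\E[e^{F(x)}\mid y]\le e^{F(y)+o(D)}.
\]
\end{lemma}

\begin{proof}
Put $v=\nabla T_S(y)$. We first show that, with probability $1-o(1)$,
\begin{equation}\label{orth}
\max_a|y_a|\le\ell,\qquad\max_a|v_a|\le1,\qquad\sup_s\Big|\sum_{a:\,y_a\le s}v_a\Big|\ll N\ell^{-10}.
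\end{equation}
The first bound is clear. Under $\lambda$, the derivative $\partial_aT$ is a sum of independent centred terms of size $O(\eta/\sqrt N)$. So it is subgaussian with variance parameter $O(\eta^2)$, and so is its conditional expectation $v_a$. This gives the second bound.

For the third, fix $s$. There is a Lipschitz function $h$ with $|h|,|h'|\le1$ and $th(t)-h'(t)=1_{t\le s}-\Phi(s)$ (see \cite[Lemma 2.3]{CGS}). With $W_a=v_ah(y_a)$, we have
\begin{equation}\label{three}
\sum_{a:\,y_a\le s}v_a=\Phi(s)\sum_av_a+\sum_a(y_aW_a-\partial_aW_a)+\sum_ah(y_a)\,\partial_a^2T_S(y).
\end{equation}
The first sum is centred, and has variance $O(\eta^2N)$ by the Poincar\'e inequality and \eqref{derivs}. The second is a Gaussian divergence. Its mean square is at most $\E|W|^2+\E\|\nabla W\|_{\HS}^2\ll\eta^2N$ (see \cite[Proposition 1.3.1]{Nu}).

As for the last sum, $\partial_a^2T$ is a sum of independent terms of size $O(\eta/N)$ under $\lambda$, so its variance is $O(\eta^2/N)$. Each $T_j$ is radial, and $\E_\lambda\Delta T_j=\E_\lambda[(|z|^2-2)T_j]=2\epsilon_j+O(\ell^{-50})$. Since $\operatorname{tr}A=0$,
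\[
\E_\lambda\partial_a^2T=\frac1N\sum_{j\text{ good}}\E_\lambda\Delta T_j\ll\ell^{-50}.
\]
So $\partial_a^2T$ has $L^2$-norm $O(\ell^{-50})$, and so does its conditional expectation $\partial_a^2T_S$. Thus \eqref{three} has $L^2$-norm $O(N\ell^{-50})$.

Apply Chebyshev's inequality at the points $s$, including $s=\infty$, where $\Phi(s)$ is a multiple of $1/\lceil\ell^{10}\rceil$. With probability $1-o(1)$, there are $O(N\ell^{-10})$ coordinates of $y$ between any two consecutive such points. As $|v_a|\le1$, this completes the proof of \eqref{orth}.

Let $d=|x-y|=|x^\downarrow-y^\downarrow|$. As in \eqref{close}, $\E d^2\ll N\ell^{-10}$, so we may assume that $\E[d\mid y]\le\eta\sqrt N$. Given $y$, the variable $d$ is a $1$-Lipschitz function of a standard Gaussian vector. Also $F(x)-F(y)\ll\eta\sqrt N\,d$. By concentration, if $C$ is a large constant, then the event $d>C\eta\sqrt N$ contributes at most $1$ to $\E[e^{F(x)-F(y)}\mid y]$.

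Suppose that $d\le C\eta\sqrt N$. By Lemma \ref{lem:F} and Taylor's theorem,
\[
F(x)-F(y)=\langle v,x-y\rangle+O(\eta^3N).
\]
Let $\tilde x=\psi_{\ell^5}(x)$. The vectors $\tilde x$ and $y$ are monotone along the ordering of $y$, with entries at most $\ell^5$ in modulus. So partial summation and \eqref{orth} give $\langle v,\tilde x-y\rangle\ll N\ell^{-5}$. If $|x_a|>\ell^5$, then $|x_a|\le2|x_a-y_a|$. Hence
\[
|\langle v,x-\tilde x\rangle|\le\sum_{|x_a|>\ell^5}|x_a|\le4d^2\ell^{-5}\ll N\ell^{-5}.
\]
Thus $F(x)-F(y)=o(D)$ uniformly on this event, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typical}]
By Lemma \ref{lem:lower} and \eqref{Ftyp}, we have $\Psi\ge e^{-(1+2\varepsilon)D}$ with $\lambda_S$-probability $1-o(1)$. For almost all orderings, this holds on at least half of the corresponding cone. So \eqref{cond} gives $n!\,\delta(\ba)\ge e^{-(1+3\varepsilon)D}$.

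In the other direction, Markov's inequality, Jensen's inequality and Lemma \ref{lem:renyi} give
\[
\E_{\lambda_S}\big[\Psi1_{\{\Psi>e^{F+\varepsilon D}\}}\big]=\mu_S\Big(\frac{d\mu_S}{d\nu_S}>e^{\varepsilon D}\Big)\le e^{-(k-1)\varepsilon D}\,\E_\nu\Big(\frac{d\mu}{d\nu}\Big)^k\le e^{-3D}.
\]
So these points contribute at most $e^{-2D}$ to \eqref{cond}, for almost all orderings. By Lemma \ref{lem:upper} and \eqref{Ftyp}, the other points contribute at most $e^{-(1-2\varepsilon)D}$, again for almost all orderings. This holds for almost all $S$ and every fixed $\varepsilon>0$, which proves the theorem.
\end{proof}

\section{Proof of corollaries}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
Fix $\varepsilon>0$, and let $\mathcal T$ be the set of orderings with $|\log(n!\,\delta(\ba))-D|\le\varepsilon D$. By Theorem \ref{thm:entropy}, its total density is $1-o(1)$. It has at most $n!\,e^{-(1-\varepsilon)D}$ elements. Conversely, a family of total density at least $\beta$ meets $\mathcal T$ in total density at least $\beta/2$. So it has at least $(\beta/2)\,n!\,e^{-(1+\varepsilon)D}$ elements.
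\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:full}]
For prime $q$ and $n=N$, Proposition \ref{prop:arith} gives $D=(c+o(1))q/\log^2q$. Apply Theorem \ref{thm:typical} and Corollary \ref{cor:cover}.
\end{proof}

\section{Open questions}

We expect Theorem \ref{thm:typical} to hold whenever $D\to\infty$, but we have proved it only for dense races. For sparse races, Proposition \ref{prop:gauss} compares $\mu_S$ with a Gaussian measure at the points typical for $\mu_S$. One would need the same comparison at the points typical for $\lambda_S$. One may also ask about the next order in the full race. Does $\log\delta(\ba)$, suitably centred and scaled, have a Gaussian limit when $\ba$ is a uniformly random ordering?

\end{document}
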